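\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\sl #1}. }{\ $\Box$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Two phases without planarity:\\ periodic Ising ferromagnets in two
dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
We show that every periodic finite-range Ising ferromagnet in two dimensions
has exactly two extremal Gibbs measures at all temperatures below the critical
one. Neither planarity nor any reflection symmetry is assumed. The result
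covers the square lattice with diagonal bonds, slabs of any thickness, and all
doubly periodic planar lattices. The proof couples an arbitrary Gibbs measure
with its translate so that they disagree at only $O(L)$ sites of a box of side
$L$. Spin-one ferromagnets are treated as well.
\end{quote}

\section{Introduction}

Aizenman \cite{Aiz} and Higuchi \cite{Hig}, building on work of Russo
\cite{Rus}, proved that each Gibbs measure of the nearest-neighbor Ising
ferromagnet on $\Z^2$ is a mixture of the plus phase $\mu^+$ and the minus
phase $\mu^-$. The physical reason is that a one-dimensional interface cannot
stay in place. This has nothing to do with the details of the lattice, and our
aim is a theorem which does not depend on them either.

By a {\em periodic ferromagnet\/} we mean a set $V$ of sites, on which $\Z^2$
acts freely with finitely many orbits, together with invariant couplings
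$J_{xy}=J_{yx}\ge0$ such that the graph with edge set $\{xy:J_{xy}>0\}$ is
connected and locally finite. The spins $\s_x=\pm1$ have the formal
Hamiltonian $-\sum_{xy}J_{xy}\s_x\s_y$, and $\beta_c$ is the infimum of all
inverse temperatures at which $\mu^+\ne\mu^-$.

\medskip\noindent
{\bf Theorem}. {\em For every periodic ferromagnet and every $\beta>\beta_c$,
each Gibbs measure has the form $a\mu^++(1-a)\mu^-$ with $0\le a\le1$.}

\medskip\noindent
The closest earlier result is due to Georgii and Higuchi \cite{GH}. Their
proof of the Aizenman--Higuchi theorem applies to planar lattices which are
symmetric under horizontal and vertical reflections, and they point out that
it does not cover $\Z^2$ with diagonal interactions. Later developments on the
square lattice also rest on planarity. These include the quantitative version
of Coquille and Velenik \cite{CV} and the extensions to Potts models in
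\cite{CDIV,GM}. Beyond planar graphs we know of three kinds of results.
Dobrushin and Shlosman \cite{DS} treat general two-dimensional systems at
sufficiently low temperature. Bodineau \cite{Bod2} and Raoufi \cite{Rao}
classify, at all temperatures, those Gibbs measures which are assumed to be
translation invariant. Coquille, van Enter, Le Ny and Ruszel \cite{CELR} show
for long-range models that the particular boundary condition of Dobrushin does
not break translation invariance. As far as we know, the theorem is new
already for $\Z^2$ with diagonal bonds and for the slab $\Z^2\times\{0,1\}$.

Without planarity a circuit of plus spins does not shield its interior, and an
interface is not a curve. We therefore do not follow interfaces at all, but
only estimate their volume. We show that in a box of side $L$ any Gibbs
measure can be realized, up to $O(L)$ errors, as $\s=\chi\tau$. Here $\tau$ is
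a sample of $\mu^+$, and $\chi$ is an {\em independent\/} sign pattern with
$O(L)$ sign changes. Shifting $\chi$ while keeping $\tau$ fixed couples the
measure with its translate. On a suitable square contour the two copies then
differ at a bounded number of sites, which forces translation invariance.

The argument draws on a number of known ideas:
\begin{itemize}
\item[--] the comparison of a state with its translate at bounded energy cost,
as in Bricmont, Lebowitz and Pfister \cite{BLP} and in \cite{CELR};
\item[--] the bound of Lebowitz and Pfister \cite{LP} on the surface tension,
and its transfer to free boundary conditions by a weak boundary field,
following Bodineau \cite{Bod1} and Severo \cite{Sev};
\item[--] the gluing of paths whose projections cross, as in the work of
Duminil-Copin, Sidoravicius and Tassion on slabs \cite{DST}, and Pisztora's
coarse graining \cite{Pis};
\item[--] the random current approach to truncated correlations of
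Duminil-Copin, Goswami and Raoufi \cite{DGR}, which Gunaratnam, Panagiotis,
Panis and Severo \cite{GPPS} simplified by sprinkling.
\end{itemize}
The results of \cite{Bod1,Sev,Pis,DGR,GPPS} are stated for the hypercubic
lattice. We need versions without lattice symmetries and in irregular domains,
and we prove these in Sections \ref{corridors} to \ref{boundary}.

For $\beta<\beta_c$ the Gibbs measure is unique. The same holds at $\beta_c$
if the spontaneous magnetization vanishes there. We do not prove that it does,
so the single value $\beta=\beta_c$ is not settled here.

\section{Set-up and basic tools}

Throughout we fix a periodic ferromagnet and numbers
$\beta_c<\beta_0<\beta_1<\beta$. The inverse temperature is $\beta$ unless
stated otherwise. We write $J_{\min}$ for the smallest positive coupling and
$m_x=\mu^+(\s_x)$. The letters $c,C$ denote positive constants which may
change from line to line and may depend on the model and on constants fixed
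earlier.

It is convenient to group the sites into {\em cells}. As shown in the
appendix, after passing to a subgroup of translations we can assume that
$V=\Z^2\times F$ with $F$ finite, and that the cells $\{z\}\times F$ have the
following properties. Two cells are called {\em adjacent\/} if their indices
are nearest neighbors in $\Z^2$.
\begin{itemize}
\item[(C1)] Each cell induces a connected graph.
\item[(C2)] Any two adjacent cells are joined by an edge.
\item[(C3)] No edge joins cells $z,z'$ with $|z-z'|>1$.
\end{itemize}
Here $|\cdot|$ is the maximum norm. All distances and diameters refer to this
norm, a site being located at its cell. A set $W\subset\Z^2$ is identified
with the subgraph induced by $W\times F$. A {\em lattice path\/} is a sequence
of successively adjacent cells. A set of cells is {\em connected\/} if it is
connected by lattice paths, and {\em $*$connected\/} if diagonal steps are
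also allowed. By (C1) and (C2), a connected set of cells is a connected graph.
We put $\La_n(z)=\{w:|w-z|\le n\}$ and $S_n(z)=\{w:|w-z|=n\}$, and omit $z$
when $z=0$.

A {\em finite ferromagnet\/} $G$ is a finite multigraph with couplings
$\kappa_e>0$; for subgraphs of our lattice, $\kappa_e=\beta J_e$. We write
$\av{\cdot}_G$ for its Ising expectation in zero field. If a vertex $g$ is
distinguished, $\av{\cdot}^+_G$ is the expectation given $\s_g=1$. As usual,
$\s_X=\prod_{x\in X}\s_x$ and $\av{\s_x;\s_y}$ is the covariance. We use the
following standard facts, for which we refer to \cite{Geo,FV,Gri,DC}.

\smallskip
$\bullet$ {\em Gibbs measures.} The Gibbs distribution $\mu^\eta_\La$ in a
finite set $\La$ is stochastically increasing in the boundary condition
$\eta$, and $\mu^+_\La$ decreases to $\mu^+$ as $\La\uparrow V$. The measure
$\mu^+$ is translation invariant, and $\mu^-$ is its image under the spin
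flip. Each element of the set $\G$ of Gibbs measures is a mixture of extremal
ones, and distinct extremal Gibbs measures are mutually singular.

$\bullet$ {\em The Griffiths and GHS inequalities.} In nonnegative fields,
$\av{\s_X}\ge0$ and $\av{\s_X\s_Y}\ge\av{\s_X}\av{\s_Y}$. Hence $\av{\s_X}$
increases with the couplings and the fields. The covariance $\av{\s_x;\s_y}$
decreases with the fields. By connectedness and periodicity, the magnetization
of the plus phase is bounded away from zero at each inverse temperature above
$\beta_c$.

$\bullet$ {\em The Ginibre--Lebowitz inequality\/} \cite{Leb}. Let $\s$ be a
sample of a finite ferromagnet in a nonnegative field. Let $\s'$ be an
independent sample of the same model with the signs of some couplings
reversed. Then for $\e,\e'=\pm1$,
\begin{equation}\label{ginibre}
E\big[(\s_X+\e\s'_X)(\s_Y+\e'\s'_Y)\big]\ge0\;.
\end{equation}
(Condition on $\s\s'$ and apply the first Griffiths inequality.)

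$\bullet$ {\em The Lee--Yang theorem.} The partition function of a finite
ferromagnet does not vanish if the complex fields at all sites have positive
real part.

$\bullet$ {\em The random-cluster measure\/} $\phi_G$. Put
$p_e=1-e^{-2\kappa_e}$. In the Edwards--Sokal coupling, a spin configuration
$\s$ and a set $\om$ of open edges have the weight
$\prod_{e\in\om}p_e\prod_{e\notin\om}(1-p_e)$ if $\s$ is constant on the
clusters of $\om$, and weight zero otherwise. The marginals are the Ising
measure and $\phi_G$, and $\av{\s_x\s_y}_G=\phi_G(x\leftrightarrow y)$. The
measure $\phi_G$ satisfies the FKG inequality. It has finite energy: given all
other edges, $e$ is open with probability between $p_e/(2-p_e)$ and $p_e$. For
a subgraph $H$, the conditional law of $\om$ in $H$ given the remaining edges
dominates $\phi_H$.

$\bullet$ {\em Double random currents\/} \cite{Aiz2}. Let $\eta_1,\eta_2$ be
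independent edge sets with weights $\prod_{e\in\eta_i}\tanh\kappa_e$,
restricted so that the set of vertices of odd degree is $X$ for $\eta_1$ and
empty for $\eta_2$. Add to $\eta_1\cup\eta_2$ each edge independently with
probability $\tanh^2\kappa_e$. The result is the trace of a double current,
and we denote its law by $P^X_G$. The switching lemma gives
\begin{gather}
P^\emptyset_G(\mbox{each cluster contains an even number of points of }Y)
=\av{\s_Y}_G^2\;,\label{switch1}\\
\av{\s_x;\s_y}^+_G=\av{\s_x\s_y}_G\;
P_G^{\{x,y\}}(x\not\leftrightarrow g)\;.\label{switch2}
\end{gather}

We close this section with three lemmas of a general nature. The first says
that an arbitrarily weak boundary field selects the plus phase. Analytic
continuation in the boundary field is a known device; cf.\ \cite{MMP}. Let
$m>0$ be half the minimal magnetization of the plus phase at $\beta_0$.

\begin{lem}{\bf (Weak boundary field)}\label{weak}
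Let $h>0$. Consider the model on $\La_{4L}$ at $\beta_0$, with free boundary
condition and with field $h$ at the sites of $S_{4L}$. If $L$ is large enough,
the magnetization at each site of $\La_L$ is at least $m$.
\end{lem}
\begin{pf}
Let $x_L\in\La_L$ be any sequence of translates of one site, and let $m'$ be
their common magnetization in the plus phase at $\beta_0$. Write $f_L(h)$ for
the magnetization at $x_L$ in the model of the lemma. Since $F$ is finite, it
suffices to show that $f_L(h)\to m'$. For $h\ge\beta_0\max_x\sum_yJ_{xy}$ this
is clear, because $f_L(h)$ then lies between the magnetizations in $\La_{4L}$
and in $\La_{4L-1}$ with plus boundary condition.

Let $Z(h,k)$ be the partition function with an extra field $k$ at $x_L$. By
the theorems of Lee--Yang and Hurwitz, $Z(h,0)$ and $Z(h,k)$ do not vanish
when $h$ and $k$ have positive real part. Their ratio is
$\cosh k+f_L(h)\sinh k$. So $f_L$ is analytic in the right half-plane and
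omits all values $-\coth k$. As $\coth k$ ranges over the right half-plane
without the point $1$, we get $|f_L+2|\ge1$. Vitali's theorem, applied to
$1/(f_L+2)$, now gives $f_L(h)\to m'$ for every $h>0$.
\end{pf}

Double currents have no FKG inequality, and connections in disjoint subgraphs
are not independent. The next lemma is a substitute for independence. It uses
the relation between double currents and the product of two Ising
configurations \cite{Lis}, which is also applied to truncated correlations in
\cite{GLMX}.

\begin{lem}{\bf (Many-pairs lemma)}\label{pairs}
Let $0<a<1$, and let $H_1,\ldots,H_N$ be edge-disjoint subgraphs of a finite
ferromagnet $G$. Suppose $u_j,v_j\in H_j$ satisfy
$\av{\s_{u_j}\s_{v_j}}_{H_j}^2\ge a$. If $N'$ is the number of $j$ for which
$u_j\leftrightarrow v_j$ in the double current, then
\[
E^\emptyset_G\big[(1-a)^{N'}\big]\le(1-a^2)^{N/2}\;.
\]
\end{lem}
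\begin{pf}
Give the clusters independent symmetric signs, and let $\xi_x$ be the sign at
$x$. By (\ref{switch1}), $\xi$ has the same moments, and so the same law, as
the product $\s\s'$ of two independent Ising configurations on $G$. If
$u_j\not\leftrightarrow v_j$ then $\xi_{u_j}\xi_{v_j}$ is symmetric. Jensen's
inequality for the exponential, applied conditionally on the clusters, thus
gives
\begin{equation}\label{jensen}
(1-a^2)^{N/2}\,E^\emptyset_G\big[(1-a)^{N'}\big]\le E\prod_{j}(1-as_j)\;,
\qquad s_j=\s_{u_j}\s_{v_j}\s'_{u_j}\s'_{v_j}\;.
\end{equation}

Let $w_j(\s,\s')$ be the Boltzmann weight of the edges of $H_j$ in both
copies, expanded in the monomials $\s_X\s'_Y$. Its coefficients are
proportional to $\av{\s_X}_{H_j}\av{\s_Y}_{H_j}$. By the second Griffiths
inequality in $H_j$,
\[
\sqrt a\,\av{\s_X}\le\av{\s_X\s_{u_j}\s_{v_j}}\le\av{\s_X}/\sqrt a\;.
\]
So each coefficient of $s_jw_j$ lies between $a$ and $1/a$ times that of
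$w_j$. Consequently each coefficient of $(1-as_j)w_j$ lies between $0$ and
$1-a^2$ times that of $w_j$. The weight of the remaining edges has nonnegative
coefficients too. Summing a product of such functions over $(\s,\s')$ yields a
quantity which increases with each coefficient. The right side of
(\ref{jensen}) is therefore at most $(1-a^2)^N$.
\end{pf}

The third lemma is the form in which we use the principle of \cite{BLP}.

\begin{lem}{\bf (Sparse disagreement)}\label{sparse}
Let $\mu,\mu'\in\G$ be extremal and $B<\infty$. Suppose that for arbitrarily
large $L$ there is a coupling $(\s,\s')$ of $\mu$ and $\mu'$ with
$E\,\#\{x\in\La_L:\s_x\ne\s'_x\}\le BL$. Then $\mu=\mu'$.
\end{lem}
\begin{pf}
For some $n\in(L/2,L]$ the expected number of disagreements on $S_n$ is at
most $2B$. With probability at least $1/2$ there are then at most $4B$ of
them. In this case $\mu^{\s}_{\La_{n-1}}(A)\ge\delta\,\mu^{\s'}_{\La_{n-1}}(A)$
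for all events $A$ in $\La_{n-1}$, where $\delta\in(0,1)$ does not depend on
$n$. Taking expectations, we find $\mu(A)+\mu'(A^c)\ge\delta/2$. As $L$ is
arbitrarily large, this holds for all local events, and by approximation for
all events. So $\mu$ and $\mu'$ are not mutually singular.
\end{pf}

\section{Percolation in corridors}\label{corridors}

A {\em corridor\/} of radius $\rho\ge0$ is a set
$W=\bigcup_{i=0}^k\La_\rho(z_i)$, where $(z_0,\ldots,z_k)$ is a lattice path
and $k\le(\rho+1)^3$. This section shows that corridors with free boundary
condition are ordered right up to their boundary.

\begin{prop}{\bf (Order in corridors)}\label{order}
There is $c_0>0$ such that for each corridor $W$ and any two cells $u,v\in W$,
\[
\phi_W(\mbox{all sites of $u$ and $v$ belong to one cluster})\ge c_0\;.
\]
\end{prop}

We project each edge onto the straight segment, possibly a point, between the
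cells of its endpoints. A {\em circuit around\/} $\La_n(z)$ is a cycle which
avoids $\La_n(z)$ and whose projection has odd winding number about $z$. Our
first step, which adapts the argument of \cite{LP}, produces open circuits.

\begin{lem}{\bf (Existence of circuits)}\label{circuits}
There is an integer $M$ such that for all large $n$ the random-cluster
configuration on $\La_{Mn}$ at $\beta_1$ contains an open circuit around
$\La_n$ with probability at least $1-e^{-n}$.
\end{lem}
\begin{pf}
Let $\phi$ be the random-cluster measure on $\La_{4L}$ at $\beta_1$. Put
$u=(0,0)$ and $v=(3L,0)$, and let $u',v'$ be their translates by
$(\frac14,\frac12)$. Set $s_e=-1$ if the projection of $e$ crosses the segment
$[u',v']$, and $s_e=1$ otherwise. A cycle is {\em frustrated\/} if the product
of its signs is $-1$. Equivalently, its winding numbers about $u'$ and $v'$
have different parity. Let $D$ be the event that no open cycle is frustrated.

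{\em Step 1. }We show that $\phi(D)\le e^{-cL}$ for large $L$. Consider the
model of Lemma \ref{weak} at inverse temperature $t\in[\beta_0,\beta_1]$, with
partition function $Z_{t,h}$ and expectation $\av{\cdot}$. A prime refers to
the same model with couplings $s_eJ_e$. Put
$\Phi(t,h)=\log(Z_{t,h}/Z'_{t,h})$. Expanding the exponentials shows that
$\Phi\ge0$. The random-cluster expansion gives $\phi(D)=e^{-\Phi(\beta_1,0)}$,
because the constraints $\s_x\s_y=s_{xy}$ on the open edges can be satisfied
exactly when $D$ occurs. Moreover,
\[
\frac{\partial\Phi}{\partial t}=\sum_eJ_e\,\delta_e\;,\qquad
\delta_{xy}=\av{\s_x\s_y}-s_{xy}\av{\s_x\s_y}'\;.
\]
For any site $o$ put $r_x=\av{\s_o\s_x}'/\av{\s_o\s_x}$. We apply
(\ref{ginibre}) to $\s_o\s_x$ and $\s_o\s_y$ with $\e'=-\e s_{xy}$ and both
values of $\e$. This gives
\[
\delta_{xy}\ge\av{\s_o\s_x}\av{\s_o\s_y}\,|r_x-s_{xy}r_y|\ge0\;.
\]
If $o,x,y\in\La_L$ and $L$ is large, depending on $h$, the factor in front is
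at least $m^4$ by Lemma \ref{weak} and the Griffiths inequalities. Now take a
frustrated cycle in $\La_L$ and choose $o$ on it. Since $r_o=1$ and the signs
multiply to $-1$, the terms $|r_x-s_{xy}r_y|$ along the cycle sum to at least
$2$. The $\delta_e$ along the cycle thus sum to at least $2m^4$.

Each of $S_1,\ldots,S_L$ contains a closed walk which winds once about $u'$
and not about $v'$, and hence contains a frustrated cycle. It follows that
\[
\Phi(\beta_1,h)\ge2m^4J_{\min}(\beta_1-\beta_0)L\;.
\]
Removing the field changes $\Phi$ by at most $64|F|hL$. As $m$ does not depend
on $h$, the claim follows by choosing $h$ small.

{\em Step 2. }Let $L=M_0n$. For $z\in\{u,v\}$ let $D_z$ be the event that
there is no open circuit around $\La_n(z)$. Let $D_0$ be the event that, for
both $z$, all edges touching $S_n(z)$ or one of the cells $z+(i,0)$,
$0\le i\le n$, are closed. On $D_0$ an open cycle has the same winding number
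about $z$ as about $z'$. It either avoids $\La_n(z)$, or lies inside and has
winding number zero. Hence $D_0\cap D_u\cap D_v\subset D$. By the FKG
inequality and finite energy,
\[
e^{-Cn}\,\phi(D_u)\,\phi(D_v)\le e^{-cM_0n}\;,
\]
where $c,C$ do not depend on $M_0$. For large $M_0$ we conclude that
$\phi(D_z)\le e^{-n}$ for one of the two points $z$. Since
$\La_{4L}\subset\La_{7L}(z)$, the lemma follows with $M=7M_0$ by monotonicity
in the graph and translation invariance.
\end{pf}

Paths whose projections cross need not be connected, so we join them by
sprinkling. For a finite set $W$ let $\om$ be a random-cluster configuration
on $W$ at $\beta_1$, and let $\zeta$ be an independent Bernoulli edge
configuration of small fixed density. Then $\phi_W$ dominates the law of
$\om\cup\zeta$. To see this, split each edge into two parallel edges with
couplings $\beta_1J_e$ and $(\beta-\beta_1)J_e$. The edges of the second kind
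dominate $\zeta$ by finite energy. Given these, the edges of the first kind
dominate $\om$.

If $\La_{2Mn}(z)\subset W$, we call the pair $(z,n)$ {\em regular\/} when
\begin{itemize}
\item[--] $\om$ has an open circuit around $\La_n(z)$ inside $\La_{Mn}(z)$,
and
\item[--] all clusters of $\om$ which meet both $\La_n(z)$ and the complement
of $\La_{Mn}(z)$ belong to one cluster of $\om\cup\zeta$.
\end{itemize}

\begin{lem}{\bf (Gluing lemma)}\label{glue}
The pair $(z,n)$ is regular with probability at least $1-Ce^{-c\sqrt n}$,
uniformly in $W$.
\end{lem}
\begin{pf}
We consider only open circuits of $\om$ around $\La_n(z)$ inside
$\La_{Mn}(z)$. Let $X$ be a set of cells. If no circuit avoids $X$ and all
edges touching $X$ are closed, there is no circuit at all. By the FKG
inequality and Lemma \ref{circuits}, the probability that no circuit avoids
$X$ is thus at most $C^{|X|}e^{-n}$. There are at most $(Cn^2)^{\sqrt n}$ sets
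of at most $\sqrt n$ cells in $\La_{Mn}(z)$. So, with probability at least
$1-Ce^{-n/2}$, each such set is avoided by some circuit.

Fix an $\om$ with this property and two clusters as in the definition. The
projection of any circuit intersects the projections of both clusters. The
circuit therefore visits cells $w,w'$ such that the first cluster meets
$\La_1(w)$ and the second meets $\La_1(w')$. If $\zeta$ contains all edges of
these two squares, the clusters are joined. Next we take a circuit avoiding
$\La_2(w)\cup\La_2(w')$, and we continue in this way, always avoiding all
squares $\La_2$ found before. This yields $\lfloor\sqrt n/50\rfloor$
independent trials, each with success probability at least $c$. It remains to
sum over the at most $Cn^4$ pairs of clusters.
\end{pf}

\begin{pf}[Proof of Proposition \ref{order}]
Consider the $1$-Lipschitz function
\[
d(w)=\min\{|w-u|,\,|w-v|,\,\dist(w,W^c)\}\;.
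\]
Join $u$ to a center $z_i$ with $u\in\La_\rho(z_i)$ by the lattice path which
always reduces a coordinate of $w-z_i$ of largest modulus. Do the same for
$v$, join the two centers along $(z_0,\ldots,z_k)$, and erase loops. Call the
resulting path $\pi$. On each of the two end pieces, the distance to the
center drops at least every second step. For $1\le t\le\rho$, all points of
$\pi$ with $d(w)\le t$ thus lie within distance $2t$ of $\{u,v\}$. Since $\pi$
has at most $C(\rho+1)^3$ points, we get
\begin{equation}\label{count}
\#\{w\in\pi:d(w)\le t\}\le Ct^3\quad\mbox{for all }t\ge1\;.
\end{equation}

Let $t_0$ be a large constant. If $\rho\le t_0$ then $W$ has bounded size and
finite energy suffices, so let $\rho>t_0$. Call $w\in\pi$ {\em far\/} if
$d(w)>t_0$, and put $n_w=\lfloor d(w)/(10M)\rfloor$. Consider the event that,
for each far $w$, the pair $(w,n_w)$ and all pairs $(z,\lfloor n_w/M\rfloor)$
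with $z\in\La_{Mn_w}(w)$ are regular. By (\ref{count}) and the gluing lemma it
fails with probability at most $\sum_{t>t_0}Ct^5e^{-c\sqrt t}$. We choose
$t_0\ge10M^2$ so that this is less than $1/2$.

Suppose the event occurs. For each far $w$ choose an open circuit $\gamma_w$
around $\La_{n_w}(w)$ in $\La_{Mn_w}(w)$. If the projections of $\gamma_w$ and
$\gamma_{w'}$ intersect, the two circuits are connected in $\om\cup\zeta$.
Indeed, let $n_w\le n_{w'}$, say. Both circuits meet $\La_1(z)$ for some cell
$z$ of $\gamma_w$, and both have diameter exceeding $2n_w$. So the regularity
of $(z,\lfloor n_w/M\rfloor)$ applies.

Now take a maximal stretch of consecutive far points of $\pi$. The {\em
hull\/} of a circuit is the union of its projection and the bounded components
of the complement. If two hulls intersect but the projections do not, then one
hull is strictly contained in the other. The hulls belonging to consecutive
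points intersect. Replace each circuit of the stretch by one whose hull
contains its own and is maximal among the hulls of the stretch. Consecutive
circuits then have intersecting projections, and so all of them lie in one
cluster of $\om\cup\zeta$.

Let $w$ be an end of the stretch, so that $d(w)=t_0+1$. If the hull of
$\gamma_{w'}$ contains $w$, then $|w-w'|\le d(w')/10$. This implies
$d(w')\le\frac{10}9d(w)$ and $\gamma_{w'}\subset\La_{t_0}(w)\subset W$. We
conclude that, with $\phi_W$-probability at least $1/2$, the squares
$\La_{t_0}$ about the two ends of each stretch are connected to each other.

These squares, and all points of $\pi$ which are not far, lie within distance
$4t_0$ of $\{u,v\}$. By the FKG inequality and finite energy, it costs only a
constant factor to require in addition that all edges of $W$ in this region
are open. Then all sites of $u$ and $v$ are connected.
\end{pf}

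\section{Relaxation to the plus phase}

We will meet regions of irregular shape whose boundary condition is only
partly plus. Here we show that the magnetization deep inside such a region is
close to $m_x$.

Let $O$ be a finite set of cells with connected complement. Its cells at
distance $1$ from $O^c$ are called {\em border cells}. A finite ferromagnet
$G$ with a distinguished vertex $g\notin O$ is an {\em $r$-frame\/} of $O$ if
\begin{itemize}
\item[(F1)] $G$ contains $O$ as an induced subgraph, and all couplings of $G$
are at least $\beta J_{\min}$;
\item[(F2)] among the sites of $O$, only those in border cells have neighbors
in $G\setminus O$;
\item[(F3)] each site of a border cell is joined to $g$ by a path of length at
most $r$ whose other vertices lie in $O$.
\end{itemize}
In this section the constants may depend on $r$, but not on $O$ or $G$.

\begin{lem}{\bf (Decay of covariances)}\label{cov}
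Let $G$ be an $r$-frame of $O$, and let $x,y$ be sites of $O$ with
$d=\dist(x,O^c)$ and $|x-y|=\lfloor d/2\rfloor$. Then
$\av{\s_x;\s_y}^+_G\le Ce^{-c\sqrt d}$.
\end{lem}
\begin{pf}
We can assume that $d$ is large and that $x$ lies in the cell $0$. By
(\ref{switch2}) it suffices to estimate
$P_G^{\{x,y\}}(x\not\leftrightarrow g)$.

{\em Step 1. }Let $0<a\le\tanh^2(\beta J_{\min})$ be a constant to be chosen
below. Write the independent edges in the definition of $P_G^{\{x,y\}}$ as the
union of two independent Bernoulli configurations $\zeta'$ and $\zeta$, where
$\zeta$ has density $a$. Let $A$ be the vertex set of the cluster of $x$ in
$\eta_1\cup\eta_2\cup\zeta'$. By parity, $y\in A$. We condition on $A$, and we
may assume that $g\notin A$.

The conditioning involves only edges touching $A$, and it forces $\eta_1$ and
$\eta_2$ to avoid the edges leaving $A$. The parity constraints inside and
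outside $A$ therefore decouple. Hence the configuration on $G\setminus A$ has
the law $P^\emptyset_{G\setminus A}$. Independently of it, each edge leaving
$A$ belongs to $\zeta$ with probability $a$.

We will construct $N\ge c\sqrt d$ edge-disjoint subgraphs $H_j\ni g$ of
$G\setminus A$, and distinct edges $e_j$ from $A$ to vertices $u_j\in H_j$,
such that $\av{\s_{u_j}\s_g}_{H_j}\ge c_1$. The constant $c_1>0$ will not
depend on $A$ or $a$, so we can take $a\le c_1^2$. If
$x\not\leftrightarrow g$, then $e_j\notin\zeta$ for each $j$ such that
$u_j\leftrightarrow g$ in $G\setminus A$. By Lemma \ref{pairs} this has
probability at most $(1-a^2)^{N/2}$, which is the required bound.

{\em Step 2. }Let $\hat A$ be the set of cells of $O$ which meet $A$, and let
$\ell=\lceil\sqrt d\,\rceil$. We first find well separated lattice paths from
$\hat A$ to $O^c$. Put $n=\lfloor d/2\rfloor$. By (F2), $A$ contains a path in
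$\La_n$ from $x$ to $S_n$. The construction is the same in all four
directions, so suppose this path reaches the top side. For
$1\le j\le n/(10\ell)$ put
\[
h_j=10\ell j\;,\qquad t_j=2d-10\ell j\;.
\]
Then $\hat A\cap\La_n$ has a cell at height $h_j$. Since $O^c$ is connected
and infinite and meets $S_d$, it also has a cell $b_j\in S_{t_j}$.
Interchanging left and right if necessary, we can assume that at least half of
the $b_j$ have abscissa $\le0$. We keep only these $N\ge c\sqrt d$ indices.

Let $\pi_j$ start in $\hat A\cap\La_n$ at height $h_j$, run to the right until
it reaches $S_{t_j}$, and then follow $S_{t_j}$ counterclockwise to $b_j$. As
$h_j$ increases and $t_j$ decreases with $j$, these paths have mutual distance
at least $10\ell$. Their length is at most $15d\le\ell^3$. We stop each
$\pi_j$ at its first border cell, so that it stays in $O$.

{\em Step 3. }We thicken a part of $\pi_j$ to a corridor. For $w\in\pi_j$ put
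\[
\alpha(w)=\dist(w,\hat A)\;,\quad\alpha'(w)=\dist(w,O^c)-1\;,\quad
\rho(w)=\min\{\alpha(w),\alpha'(w),\ell\}\;.
\]
Then $\La_{\rho(w)}(w)\subset O$. We have $\rho=\alpha$ at the start of
$\pi_j$ and $\rho=\alpha'$ at its end. Let $z$ be the last point with
$\rho=\alpha$, and let $z'$ be the first point from $z$ on with
$\rho=\alpha'$. Any point strictly between them has $\alpha,\alpha'>\ell$. So
either the subpath from $z$ to $z'$ has at most one step, or $\rho=\ell$ all
along it. If $\rho_0$ is the minimum of $\rho$ on this subpath, then in both
cases $\rho(z),\rho(z')\le\rho_0+1$.

Suppose $\rho_0\ge1$. The squares of radius $\rho_0-1$ about the points of the
subpath form a corridor $W\subset O\setminus\hat A$. The square
$\La_{\rho(z)}(z)$ meets $A$, so it contains a path $p$ of bounded length from
$W$ to $A$. The square $\La_{\rho(z')}(z')$ contains a border cell, so (F3)
provides a path $q$ of bounded length from $W$ to $g$ inside $O\cup\{g\}$. If
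$\rho_0=0$, the same two squares give a path $q$ of bounded length directly
from $A$ to $g$.

If $q$ meets $A$, let $e_j$ be the edge by which it leaves $A$ for the last
time, and let $H_j$ be the rest of $q$. Otherwise let $e_j$ be the edge by
which $p$ first enters $A$, and let $H_j$ consist of $W$, $q$ and the part of
$p$ before $e_j$. In both cases $u_j$ is the endpoint of $e_j$ outside $A$.
Proposition \ref{order} and the Griffiths inequalities give
$\av{\s_{u_j}\s_g}_{H_j}\ge c_1$. Apart from $g$, all vertices of $H_j$ and
$e_j$ lie within distance $\ell+C$ of $\pi_j$. So different indices use
different edges, and the construction is complete.
\end{pf}

\begin{cor}{\bf (Magnetization in a frame)}\label{relax}
If $G$ is an $r$-frame of $O$, $x\in O$ and $d=\dist(x,O^c)$, then
\[
|\av{\s_x}^+_G-m_x|\le Ce^{-c\sqrt d}\quad\mbox{and}\quad
0\le\mu^+_O(\s_x)-m_x\le Ce^{-c\sqrt d}\;.
\]
\end{cor}
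\begin{pf}
We can assume that $d\ge2$. Put $n=\lfloor d/2\rfloor$ and
$a_k=\mu^+_{\La_{k-1}(x)}(\s_x)$. Starting from $\av{\cdot}^+_G$, fix the
spins on $S_n(x)$ to be $+1$, one after the other. Fixing $\s_y$ raises the
magnetization at $x$ by $\av{\s_x;\s_y}/(1+\av{\s_y})$, computed in the
current state. By the Griffiths and GHS inequalities this lies between $0$ and
$\av{\s_x;\s_y}^+_G$. At the end the magnetization is $a_n$. Lemma \ref{cov}
thus gives
\[
0\le a_n-\av{\s_x}^+_G\le Ce^{-c\sqrt d}\;.
\]
In particular this applies to the square $\La_{2k-1}(x)$ with its exterior
contracted to $g$, which is an $|F|$-frame. Hence
$a_k-a_{2k}\le Ce^{-c\sqrt k}$ for all $k$. Summing over $k=n,2n,4n,\ldots$ we
obtain $0\le a_n-m_x\le Ce^{-c\sqrt n}$. Both assertions follow, since
$m_x\le\mu^+_O(\s_x)\le a_n$.
\end{pf}

\section{Size of the phase boundary}\label{boundary}

We now come to the decomposition announced in the introduction. A function on
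cells will also be regarded as a function on sites.

\begin{prop}{\bf (Phase decomposition)}\label{decomp}
There are constants $K$ and $C$ with the following property. Let $\mu\in\G$,
let $L$ be a positive multiple of $K$, and put $\La=[-L,L)^2\cap\Z^2$. Then
one can couple $\s$ with law $\mu$, $\tau$ with law $\mu^+$, and a random
function $\chi:\Z^2\to\{-1,1\}$ in such a way that
\begin{itemize}
\item[\rm(a)] $\chi$ and $\tau$ are independent;
\item[\rm(b)] the expected number of sites $x\in\La$ with
$\s_x\ne\chi_x\tau_x$ is at most $CL$;
\item[\rm(c)] the expected number of pairs of adjacent cells on which $\chi$
differs is at most $CL$.
\end{itemize}
\end{prop}

Let $K$ be a large multiple of $10$. The translates of $[0,K)^2\cap\Z^2$ by
$K\Z^2$ are called {\em blocks}. A {\em piece\/} is a block or the union of
two blocks with a common side. The clusters of a piece are formed by the open
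edges with both endpoints in it, and such a cluster is {\em large\/} if its
diameter is at least $K/10$. A piece is {\em good\/} if it has exactly one
large cluster, and this cluster contains an entire cell on each of the four
sides. Otherwise it is {\em bad}. The next proof follows the strip-by-strip
method of \cite{Pis}.

\begin{lem}{\bf (Good pieces)}\label{good}
Let $\e>0$. If $K$ is large enough, the following holds for each piece $P$ and
each finite ferromagnet $G\supset P$. Under $\phi_G$, conditionally on all
edges not in $P$, the piece $P$ is bad with probability at most $\e$.
\end{lem}
\begin{pf}
A strip of width $2\lfloor\sqrt K\rfloor+1$ running across $P$ is a corridor.
By Proposition \ref{order} and the FKG inequality, any four prescribed cells
of the strip lie in one cluster of the strip with probability at least
$c_0^3$, whatever the state of the other edges. There are at least $c\sqrt K$
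disjoint strips, so a large cluster exists with probability at least
$1-e^{-c\sqrt K}$.

Let $x,x'$ be sites, possibly equal, in the same column of cells. Between this
column and the one $K/10$ further right we place $c\sqrt K$ disjoint vertical
strips, and we examine them from left to right. For each strip we first reveal
the edges of $P$ with an endpoint to its left. Suppose these connect both $x$
and $x'$ to the strip. Then, with conditional probability at least $c_0^3$,
the strip joins $x$ and $x'$ to each other and to entire cells on the top and
bottom sides of $P$. We sum over $x,x'$. Outside an event of probability
$CK^4e^{-c\sqrt K}$, any two sites in one column whose clusters extend $K/10$
to the right thus belong to the same cluster, and this cluster contains a top
cell and a bottom cell. The same holds with rows in place of columns.

When both statements hold, each large cluster contains a cell on all four
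sides. Any two large clusters then meet the leftmost column, and so they
coincide.
\end{pf}

Fix a boundary condition $\eta$, and consider the Edwards--Sokal coupling
$(\s,\om)$ for $\mu^\eta_\La$. Here $\om$ lives on the edges touching $\La$.
We explore $\om$ from the outside by growing a union $R$ of blocks. Initially
$R$ consists of all blocks outside $\La$ and the outermost ring of blocks in
$\La$. As long as there is a bad piece in $R\cap\La$ at distance $1$ from
$R^c$, we take the first such piece in some fixed order and add to $R$ all
blocks at distance $1$ from it.

From now on $R$ denotes the final set, and $U=R^c$. Clearly $R$ is connected,
and each piece in $R\cap\La$ at distance $1$ from $U$ is good. Each decision
involves only pieces inside the current set. Therefore the event $\{R=R'\}$
depends only on the edges inside $R'$.

\begin{lem}{\bf (Size of the explored set)}\label{size}
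If $K$ is large enough then $E\,|R\cap\La|\le CL$, uniformly in $\eta$.
\end{lem}
\begin{pf}
Let $T$ be the number of bad pieces used. They are distinct, and
$|R\cap\La|\le C(L+T)$. Call two pieces neighbors if their distance is at most
$1$. The pieces used, together with the at most $L$ blocks of the initial
ring, form a connected family in this graph of bounded degree. So when $T=t$
there are at most $C_0^{t+L}$ possibilities for the set of pieces used, with
an absolute constant $C_0$. A piece overlaps at most nine pieces, itself
included. Hence any $t$ pieces include at least $t/9$ disjoint ones.

Let $\phi$ be the random-cluster measure on $\La$ with the exterior contracted
to one vertex. Choose $\e$ with $C_0\,\e^{1/9}\le e^{-1}$, and choose $K$
according to Lemma \ref{good}. Then $\phi(T=t)\le C_0^Le^{-t}$. The law of
$\om$ is $\phi$ conditioned on the event that no open path joins exterior
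sites where $\eta$ has opposite signs. This event occurs when all edges
leaving $\La$ are closed, so it has probability at least $e^{-CL}$. It follows
that $P(T=t)\le e^{CL-t}$, and so $E\,T\le CL$.
\end{pf}

We fix such a $K$. An {\em $R$-cluster\/} is a cluster formed by the open
edges with both endpoints in $R$. Let $O$ be a $*$connected component of $U$.
Its complement is connected, because $R$ is connected and each cell of another
component is joined to $R$ by a straight lattice path avoiding $O$. Let
$\partial O$ be the set of blocks at distance $1$ from $O$. These lie in
$R\cap\La$. We recall a standard fact \cite{Tim}: if a finite $*$connected
subset of $\Z^2$ has connected complement, then the set of points at distance
$1$ from it is connected. Applied to the lattice of blocks, this shows that
$\partial O$ is connected.

\begin{lem}{\bf (Shielding lemma)}\label{shield}
There is exactly one $R$-cluster $g_O$ of diameter at least $K/2$ at distance
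$1$ from $O$. It contains the large clusters of all blocks of $\partial O$.
\end{lem}
\begin{pf}
All pieces made of blocks of $\partial O$ are good. The large clusters of two
such blocks with a common side therefore lie in the large cluster of their
union. As $\partial O$ is connected, the large clusters of all these pieces
belong to one $R$-cluster $g_O$. It has diameter at least $K-1$ and distance
$1$ from $O$.

Consider any $R$-cluster of diameter at least $K/2$ at distance $1$ from $O$.
It contains a connected subgraph $\Gamma$ of diameter exactly $K/2$ at
distance $1$ from $O$. All blocks met by $\Gamma$ belong to $\partial O$. Call
the points of $K\Z^2-(\frac12,\frac12)$ {\em corners}. Their
$K/5$-neighborhoods have diameter less than $K/2$ and mutual distance greater
than $1$. So $\Gamma$ has a site $w$ outside all of them. Moreover, $\Gamma$
contains a path in $\La_{K/10}(w)$ from $w$ to $S_{K/10}(w)$. This square
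encloses no corner, so it meets only one block or two blocks with a common
side. The path thus lies in the large cluster of a piece made of blocks of
$\partial O$, and hence in $g_O$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{decomp}]
Sample $\eta$ from $\mu$ and then $(\s,\om)$ as above, so that $\s$ has law
$\mu$. On each $*$connected component $O$ of $U$ let $\chi$ be the spin of
$g_O$. On $R$ let $\chi=1$. If $\chi$ differs on two adjacent cells, one of
them lies in $R\cap\La$. So (c) follows from Lemma \ref{size}.

Call an $R$-cluster {\em loose\/} if it has distance $1$ from $U$ and diameter
less than $K/2$. The components of $U$ have distance greater than $K$ from
each other and from $\La^c$. A loose cluster therefore lies in $\La$ and has
distance $1$ from only one component. Let $\mathcal H$ be the $\s$-algebra
generated by $\eta$, $R$, the edges inside $R$, and the spins of all
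$R$-clusters which are not loose. Then $\chi$ is $\mathcal H$-measurable.

For each $O$ let $G_O$ be the graph of all edges touching $O$, with each
$R$-cluster contracted to a vertex. By the shielding lemma, its vertices
outside $O$ are $g_O$ and some loose clusters. We sum the Edwards--Sokal
weight over the edges touching $U$, none of which has been revealed. This
shows that, given $\mathcal H$, the spins on the various $G_O$ are independent
Ising configurations, each conditioned only on the spin at $g_O$. In
particular,
\[
E[\chi_x\s_x\,|\,\mathcal H]=\av{\s_x}^+_{G_O}\quad\mbox{for }x\in O\;.
\]

Next we check that $G_O$ is a $2K^2|F|$-frame of $O$. Properties (F1) and (F2)
are clear. For (F3), let $Q\subset O$ be a block containing a border cell.
Either $Q$, or a block of $O$ having a common side with $Q$, has a common side
with a block of $\partial O$. On this side, the latter block has a cell which
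is entirely contained in $g_O$. Now (C1) and (C2) give the required path.

Given $\mathcal H$, the law of $\chi\s$ on $U$ is a mixture of Gibbs
distributions in $U$. It is therefore dominated by $\mu^+_U$, and so is the
restriction of $\mu^+$ to $U$. Conditionally on $\mathcal H$, we couple
$\chi\s$ and a sample $\tau$ of $\mu^+$ so that on $U$ both lie below one
sample of $\mu^+_U$. The conditional law of $\tau$ is always $\mu^+$, which
proves (a). In a monotone coupling, two spins differ with probability equal to
half the difference of their means. Since $\mu^+_U$ is the product of the
$\mu^+_O$, Corollary \ref{relax} gives
\[
P(\s_x\ne\chi_x\tau_x\,|\,\mathcal H)\le Ce^{-c\sqrt{\dist(x,O^c)}}
\le C\sum_{w\in R\cap\La}e^{-c\sqrt{|x-w|}}\quad\mbox{for }x\in O\;.
\]
The second inequality holds because a cell of $O^c$ nearest to $x$ lies in
$R\cap\La$. Summing over $x\in U$ and adding the sites of $R\cap\La$, we
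obtain at most $C|R\cap\La|$. So (b) also follows from Lemma \ref{size}.
\end{pf}

\section{Absence of further phases}

For $z\in\Z^2$ let $\vartheta_z$ be the translation
$(\vartheta_z\s)_x=\s_{x+z}$. The independence in Proposition \ref{decomp}
lets us move the phase boundary without moving the fluctuations inside the
phases.

\begin{prop}{\bf (Translation invariance)}\label{invariance}
Each $\mu\in\G$ is invariant under all $\vartheta_z$.
\end{prop}
\begin{pf}
We can assume that $\mu$ is extremal and that $z$ is a unit coordinate vector.
Take $(\s,\chi,\tau)$ from Proposition \ref{decomp}. By (a) and the invariance
of $\mu^+$, the pair $(\chi,\vartheta_{-z}\tau)$ has the same law as
$(\chi,\tau)$. On an enlarged probability space we can thus find $\tilde\s$
such that $(\tilde\s,\chi,\vartheta_{-z}\tau)$ has the same law as
$(\s,\chi,\tau)$. The configuration $\s'=\vartheta_z\tilde\s$ has the law
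$\mu\circ\vartheta_z^{-1}$, which is again an extremal Gibbs measure. We have
$\s_x=\s'_x$ as soon as
\[
\s_x=\chi_x\tau_x\;,\qquad\tilde\s_{x+z}=\chi_{x+z}\,\tau_x\;,\qquad
\chi_x=\chi_{x+z}\;.
\]
By (b) and (c), the expected number of sites $x\in\La_{L-2}$ violating one of
these equations is at most $CL$. Lemma \ref{sparse} now shows that
$\mu=\mu\circ\vartheta_z^{-1}$.
\end{pf}

It remains to identify the invariant Gibbs measures. Results of this kind are
known \cite{Bod2,Rao}, but in our setting the decomposition gives the answer
directly.

\medskip
\begin{pf}[Proof of the Theorem]
Let $\mu\in\G$, and let $f$ depend only on the spins in $\La_k$. Take
$(\s,\chi,\tau)$ from Proposition \ref{decomp}. We have
$f(\vartheta_z\s)=f(\chi_z\,\vartheta_z\tau)$ whenever $\chi$ is constant on
$\La_k(z)$ and $\s=\chi\tau$ there. By (b) and (c), the expected number of
$z\in\La$ for which this fails is $O(L)$. We average over the $4L^2$ cells
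$z\in\La$, using Proposition \ref{invariance} and (a). The result is
\[
\mu(f)=a_L\,\mu^+(f)+(1-a_L)\,\mu^-(f)+O(1/L)\;,
\]
where $a_L$ is the expected fraction of cells of $\La$ with $\chi=1$. The
numbers $a_L$ do not depend on $f$, and a subsequence converges to some
$a\in[0,1]$. Hence $\mu=a\mu^++(1-a)\mu^-$.
\end{pf}

\section{Extensions}

Since the theorem allows any periodic graph, it passes to models which can be
rewritten as periodic ferromagnets, even if the rewriting destroys planarity.
The simplest case is that of couplings $\e_x\e_yJ_{xy}$ with signs
$\e_x=\pm1$, which the substitution $\s_x\to\e_x\s_x$ reduces to $J_{xy}$.
This covers the antiferromagnet in zero field on any bipartite periodic graph.

A less immediate case is the spin-one (Blume--Capel) model. Its spins
$s_x\in\{-1,0,1\}$ have the a priori weights $1,\lambda,1$ and the Hamiltonian
$-\sum_{xy}J_{xy}s_xs_y$, with $J$ as before. The value $\lambda=1$ gives the
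usual spin-one Ising model. Let $\beta_c(\lambda)$ be the infimum of all
$\beta$ at which the plus phase has positive magnetization.

\begin{cor}{\bf (Spin-one ferromagnets)}
For $0<\lambda\le2$ and $\beta>\beta_c(\lambda)$, the spin-one model has
exactly two extremal Gibbs measures.
\end{cor}
\begin{pf}
We use Griffiths' device of writing $s_x=(\s_{x,1}+\s_{x,2})/2$. Couple
$(x,i)$ to $(y,j)$ with strength $\beta J_{xy}/4$, and $(x,1)$ to $(x,2)$ with
strength $\kappa=\frac12\log(2/\lambda)\ge0$. This defines a periodic
ferromagnet $I(\beta,\kappa)$ at inverse temperature $1$. A Gibbs measure of
the spin-one model lifts to a Gibbs measure of $I(\beta,\kappa)$: split each
zero spin independently into $(+,-)$ or $(-,+)$ with equal probability. By the
theorem, it thus suffices to show that $I(\beta,\kappa)$ stays magnetized when
all its couplings are multiplied by some $t<1$.

For $\kappa=0$ this is clear. Otherwise pick
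$\beta'\in(\beta_c(\lambda),\beta)$ and a small $b>0$. Consider
$I(\beta',\kappa)$ in a finite volume with plus boundary condition. For each
$x$ in this volume choose a neighbor $y$, and multiply the Boltzmann weight by
\begin{multline*}
(1+b\,\s_{x,1}\s_{y,1})(1+b\,\s_{x,2}\s_{y,1})(1-b^2\s_{x,1}\s_{x,2})\\
=1-b^4+(b-b^3)(\s_{x,1}+\s_{x,2})\,\s_{y,1}\;.
\end{multline*}
The coefficients on the right are nonnegative. So the magnetization does not
decrease, by the second Griffiths inequality. The effect on the couplings is
to lower $\kappa$ by $\operatorname{artanh}b^2$ and to raise each of the
others by at most $2\operatorname{artanh}b$. For small $b$ the new couplings
are positive and at most $t$ times those of $I(\beta,\kappa)$, where $t<1$
does not depend on the volume. Monotonicity in the couplings completes the
proof.
\end{pf}

The Griffiths, GHS and Lee--Yang theorems tie our method to the absence of an
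external field. In particular, we do not recover the results of \cite{GH} on
staggered fields and on the hard-core gas. We also obtain no finite-volume
error bound like that of \cite{CV}.

\section{Appendix}

Here we construct cells with the properties (C1) to (C3). By choosing one site
in each orbit we obtain an equivariant position map $V\to\Z^2$ with finite
fibers. Periodicity and connectedness provide a number $r$ with two properties.
All edges have length at most $r$, and any two sites whose positions have
distance at most $1$ are joined by a path staying within distance $r$ of both.

Let $k$ be large and $Q_z=kz+[0,k)^2$. The sites with position in
$kz+[r,k-r)^2$ all belong to one component $V^0_z$ of the graph induced by the
sites with position in $Q_z$. Each site has graph distance at most $r'$ from
$\bigcup_zV^0_z$, where $r'$ does not depend on $k$. Assign each site to the
index $z$ for which $V^0_z$ is nearest in graph distance, taking the
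lexicographically smallest index in case of a tie. Let $V_z$ be the set of
sites assigned to $z$.

The rule commutes with translations by $k\Z^2$. So $V$ is identified with
$\Z^2\times F$, where $F=V_0$ and $k\Z^2$ acts by shifting the first factor. A
shortest path from a site of $V_z$ to $V^0_z$ stays in $V_z$, which gives
(C1). The sites of $V_z$ lie within distance $rr'$ of $Q_z$, which gives (C3)
for large $k$. Finally, let $z$ and $z'$ be nearest neighbors. There is a path
from $V^0_z$ to $V^0_{z'}$ staying within distance $r+1$ of the segment
between the centers of $Q_z$ and $Q_{z'}$. For large $k$ it meets no cells
other than $V_z$ and $V_{z'}$. This proves (C2).

\end{document}
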